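\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sing}{Sing}
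\DeclareMathOperator{\Hess}{Hess}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Hyperk\"ahler fillings]{On Hyperk\"ahler Fillings and the Hartogs Phenomenon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The boundary value problem for hyperk\"ahler metrics is solved for strictly
pseudoconvex boundaries in every dimension $4n\geq 8$. The boundary datum is a
triple of closed 2-forms on a compact $(4n{-}1)$-manifold, modelled at each
point on a hyperplane in $\bH^n$. Every smooth strictly pseudoconvex datum is
shown to bound a unique hyperk\"ahler space with at most finitely many singular
points, and a necessary and sufficient condition for smoothness is given. It
follows that hyperk\"ahler metrics of dimension at least eight have the Hartogs
property: on a Stein manifold they extend across any compact set with connected
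complement, whatever their behaviour near that set is allowed to be. Both
statements are false in dimension four. The proof rests on a Fujiki relation for
manifolds with boundary and on a boundary inequality, which together force the
solution of a Dirichlet problem for the complex Monge--Amp\`ere equation to be
hyperk\"ahler. An appendix solves this Dirichlet problem in the presence of
singular points.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
The subject of this paper is the reconstruction of a hyperk\"ahler manifold from
its boundary. We show that from dimension eight onwards a strictly pseudoconvex
boundary can always be filled in, provided that isolated singular points are
admitted.

A hyperk\"ahler structure on a $4n$-manifold $M$ is a triple of closed 2-forms
$(\omega_1,\omega_2,\omega_3)$ which is linearly equivalent at each point to the
standard triple of $\bH^n$. If $M$ has a boundary $N$, the pull-backs
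$\gamma_i$ of these forms to $N$ are closed, and are equivalent at each point to
the restriction of the standard triple to a hyperplane. We call a compact
manifold with such a triple an \emph{hk-boundary}. The definition is intrinsic:
no ambient manifold and no analyticity are presupposed. The kernel of
$\gamma_2+i\gamma_3$ is a CR structure on $N$, and the hk-boundary is
\emph{strictly pseudoconvex} if this CR structure is. For instance, a compact
hypersurface with definite second fundamental form in any hyperk\"ahler
manifold, however incomplete, has this property. For $n\geq2$ our results are
the following.

\medskip
\begin{itemize}[itemsep=8pt,leftmargin=20pt]
\item[A)] \emph{Every strictly pseudoconvex hk-boundary of dimension $4n-1$
bounds a unique compact hyperk\"ahler space with finitely many singular points.
For a generic choice of complex structure, this space is the normal Stein
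filling of the CR manifold $N$. The hk-boundary is the strictly pseudoconvex
boundary of a compact hyperk\"ahler manifold if and only if that Stein filling
is smooth.}
\item[B)] \emph{Let $W$ be a Stein manifold of complex dimension $2n$ and
$K\subset W$ a compact set with connected complement. Every hyperk\"ahler
structure on $W\setminus K$ compatible with the complex structure extends to a
hyperk\"ahler structure on $W$.}
\end{itemize}
\medskip

\noindent
Thus compact hyperk\"ahler manifolds with strictly pseudoconvex boundary are
parametrised by solutions of a system of equations on the boundary alone. In
particular, \emph{every} small deformation of the boundary triple of such a
manifold is induced by a hyperk\"ahler structure.

Locally, hyperk\"ahler metrics are as plentiful as holomorphic functions. This
is seen most explicitly in the harmonic space method of Galperin, Ivanov,
Ogievetsky and Sokatchev \cite{GIOS}, in which the germ of a metric is encoded
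in an unconstrained holomorphic prepotential. A mathematical formulation of the
method is due to Devchand and Spiro \cite{DS}. Descriptions of this kind produce
a metric near a point. They do not tell how far it extends, nor whether it stays
positive definite on the way. Statements A and B are answers to this global
question, and show that the analogy with several complex variables reaches as
far as the theorems of Hartogs, Bochner and Rossi. Prepotentials are not used in
the proofs.

The boundary value problem has so far been studied in dimension four, where
hk-boundaries are known as closed framings. Bryant \cite{Br} showed that real
analytic closed framings are induced on hypersurfaces of hyperk\"ahler
manifolds, whereas smooth ones need not be. Fine, Lotay and Singer \cite{FLS}
asked which framings near a given boundary value are again boundary values. The
answer involves a frequency condition for a boundary Dirac operator, which
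excludes infinitely many directions. The problem is developed further by
Donaldson \cite{Do} and H.~Liu \cite{Liu}. In higher dimensions the equations
are overdetermined, and the Hartogs property of their linear relatives is
classical: see Ehrenpreis \cite{Eh} and, for the Cauchy--Fueter systems, Pertici
\cite{Pe} and W.~Wang \cite{Wa}. Gaussier and Zimmer \cite{GZ} have proved a
Hartogs theorem for locally symmetric Hermitian metrics, whose germs depend on
finitely many parameters. We know of no earlier filling or extension theorem of
this kind for hyperk\"ahler metrics of dimension greater than four.

Our argument has a model in the compact case. There, Yau's theorem gives a
Ricci-flat metric on a K\"ahler holomorphic symplectic manifold and Bochner's
principle shows that it is hyperk\"ahler \cite{Be1}. On a domain, the place of
Yau's theorem is taken by the Dirichlet problem of Caffarelli, Kohn, Nirenberg
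and Spruck \cite{CKNS}. Its solution has the prescribed boundary potential, but
there is no evident reason why it should have the prescribed normal derivative
or be hyperk\"ahler. We obtain both properties at once from a chain of
inequalities
$$
0\ \leq\ \text{(failure to be hyperk\"ahler)}\ \leq\
\text{(boundary integral)}\ \leq\ 0 .
$$
The first is the inequality between the arithmetic and geometric means. The
second comes from Stokes' theorem and a version, for manifolds with boundary, of
Fujiki's relation \cite{Fj}. The third is a pointwise consequence of
pseudoconvexity. The last two are the new ingredients, and both need $n\geq2$.
Positivity of the metric is also essential, and we make no claim in indefinite
signature. Nor do we determine the asymptotics of the metric at the singular
points.

\smallskip
\emph{Structure of the paper.}
Section \ref{basic} fixes notation and collects the linear algebra and the facts
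on Stein spaces that we need. In Sect.\ \ref{boundaries} and \ref{main} we
define hk-boundaries and their fillings, and state the two main theorems and
their corollaries. Sect.\ \ref{forms} extends the boundary forms to the Stein
filling and proves the Fujiki relation. The main theorems are proved in Sect.\
\ref{existence} and \ref{uniqueness}. Sect.\ \ref{recipe} summarises the
construction and shows by examples that its hypotheses are needed. The appendix
treats the Dirichlet problem.

\section{Basic notions}\label{basic}

\subsection{The flat model}
Throughout, $m=2n$ and $d^c=\frac i2(\db-\p)$, so that $dd^c=i\p\db$. On a
manifold with boundary all structures are smooth up to the boundary. On
$\bH^n=\bC^{m}$, with coordinates $z_k,w_k$, $1\le k\le n$, we set
$$
\omega^o_1=\frac i2\sum_k(dz_k\wedge d\bar z_k+dw_k\wedge d\bar w_k),\qquad
\Omega^o=\omega^o_2+i\omega^o_3=\sum_k dz_k\wedge dw_k .
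$$
For $x\in\bC^3$ and $q(x)=x_1^2+x_2^2+x_3^2$, rotation invariance gives
\begin{equation}\label{flat}
(x\cdot\omega^o)^{m}=q(x)^n(\omega_1^o)^m,\qquad
(x\cdot\omega^o)^{n+1}=0\quad\text{if } q(x)=0 .
\end{equation}

A \textbf{hyperk\"ahler structure} is a triple
$\omega=(\omega_1,\omega_2,\omega_3)$ of closed 2-forms which is linearly
equivalent to $\omega^o$ at each point. By \cite[Lemma 6.8]{Hi} this agrees with
the usual definition. For each unit vector $a\in\bR^3$, the form $a\cdot\omega$
is the K\"ahler form of a complex structure $I_a$. We write $I$ for
$I_{(1,0,0)}$, and then $\Omega=\omega_2+i\omega_3$ is $I$-holomorphic. Since
the metric is Ricci-flat, the forms $\omega_i$ are real analytic in interior
holomorphic coordinates of any $I_a$. The group $\SO_3$ acts on triples by
\textbf{rotations}.

\subsection{Two invariants of a Hermitian form}
Given a $(2,0)$-form $\Omega$, put
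$$
\Theta=\Omega\wedge\ol\Omega,\qquad \mu=c_n\Theta^n .
$$
If $\Omega$ is non-degenerate and $\alpha$ is a real $(1,1)$-form, define
$\rD(\alpha)$ and $\rS(\alpha)$ by
\begin{equation}\label{DS}
\alpha^m=\rD(\alpha)\,\mu,\qquad
b_n\,\alpha^2\wedge\Theta^{n-1}=\rS(\alpha)\,\mu .
\end{equation}
The positive constants $b_n,c_n$ are fixed by requiring $\rD(\omega_1^o)=1$ and
$\rS(\omega_1^o)=n$ for $\Omega=\Omega^o$. In coordinates in which
$\Omega=\Omega^o$, identify $\alpha$ with its Hermitian matrix, normalised so
that $\omega_1^o$ is the identity. Expanding \eqref{DS}, we find
\begin{equation}\label{DScoord}
\rD(\alpha)=\det\alpha,\qquad
\rS(\alpha)=\sum_{k,l}\big(\alpha_{z_k\bar z_l}\alpha_{w_k\bar w_l}
-\alpha_{z_k\bar w_l}\alpha_{w_k\bar z_l}\big).
\end{equation}

\begin{lem}\label{amgm}
If $\alpha>0$, then $\rS(\alpha)>0$. If moreover $\rD(\alpha)=1$, then
$\rS(\alpha)\geq n$, with equality if and only if
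$(\alpha,\Re\Omega,\Im\Omega)$ is linearly equivalent to $\omega^o$.
\end{lem}

\begin{proof}
Put $\Omega$ in normal form in an $\alpha$-unitary basis and rescale. This gives
coordinates in which $\Omega=\Omega^o$ and $\alpha$ is diagonal, with
$\alpha_{z_k\bar z_k}=\alpha_{w_k\bar w_k}=\lambda_k>0$. Then
$\rD=\prod\lambda_k^2$ and $\rS=\sum\lambda_k^2$.
\end{proof}

Now let $T'=\{z_1=0\}$ and $\nu=\frac i2dz_1\wedge d\bar z_1$. By
\eqref{DScoord}, the derivatives of $\rD$ and $\rS$ in the direction $\nu$
depend only on $\alpha|_{T'}$:
\begin{equation}\label{derivs}
\rD'(\alpha):=\tfrac{d}{dt}\rD(\alpha+t\nu)=\det(\alpha|_{T'}),\qquad
\rS'(\alpha):=\tfrac{d}{dt}\rS(\alpha+t\nu)=\alpha_{w_1\bar w_1}.
\end{equation}

\begin{lem}\label{boundaryineq}
Let $n\geq2$. If $\alpha>\omega^o_1$ on $T'$, then $\rD'(\alpha)>\rS'(\alpha)$.
If $0<\alpha<\omega_1^o$ on $T'$, then $\rD'(\alpha)<\rS'(\alpha)$.
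\end{lem}

\begin{proof}
The diagonal entry $\rS'(\alpha)$ lies between the least and the greatest of the
$2n-1\geq3$ eigenvalues of $\alpha|_{T'}$. If they all exceed $1$, their product
exceeds the greatest. If they all lie in $(0,1)$, their product is smaller than
the least.
\end{proof}

\subsection{Stein fillings}\label{stein}
Let $N$ be a compact connected strictly pseudoconvex CR manifold of dimension
$2m-1\geq7$. We use three classical facts.

\begin{itemize}[itemsep=4pt,leftmargin=30pt]
\item[S1)] $N$ is the boundary of a domain $X=\{\rho<0\}$, relatively compact in
a normal Stein space $X^+\subset\bC^k$ which has finitely many singular points,
all in $X$. Here $\rho$ is smooth and strictly plurisubharmonic, and
$d\rho\neq0$ on $N$ \cite{BdM,HL,Oh,Ro}.
\item[S2)] Smooth CR functions on $N$ extend to holomorphic functions on $X$,
smooth up to $N$ \cite{KR}. Hence $\ol X=X\cup N$ is determined by $N$. It is
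the \textbf{Stein filling} of $N$.
\item[S3)] The Kohn--Rossi group $H^{0,1}(N)$ has the same dimension as the sum
of the local cohomology groups $H^2_{\{p\}}(X,\cO)$ at the singular points
\cite{Ya}. It therefore vanishes if $X$ is Cohen--Macaulay.
\end{itemize}

\noindent
We take $X^+=\{\rho<\delta\}$ with $\delta$ small, so that $X^+$ retracts onto
$\ol X$ and $\ol X$ is holomorphically convex in $X^+$. Let
$\pi\colon Y^+\to X^+$ be a resolution by blow-ups over the singular points,
such that $F=\pi^{-1}(\Sing X)$ is a simple normal crossing divisor. Set
$$
Y=\pi^{-1}(\ol X),\qquad X^\circ=\ol X\setminus\Sing X=Y\setminus F .
$$
Both $Y$ and $X^\circ$ are manifolds with boundary $N$, and $Y$ is compact. We
denote the inclusion of $N$ by $\iota$. If $X$ is smooth, $F$ is empty.

There is an effective divisor $E$ with support $F$ such that $-E$ is
$\pi$-ample. Let $s_E$ be its defining section. Choose a metric on $\cO(E)$ such
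that $|s_E|=1$ near $N$ and such that the form $\kappa_0=dd^c\log|s_E|^2$,
extended smoothly across $F$, is positive near $F$. After multiplying $\rho$ by
a large constant, $\kappa=\kappa_0+dd^c\rho$ is a K\"ahler form on $Y$, and
\begin{equation}\label{ell}
\ell=\log|s_E|^2+\rho\colon\ X^\circ\longrightarrow(-\infty,0]
\end{equation}
is a proper function with $dd^c\ell=\kappa$ and $\ell^{-1}(0)=N$. A Morse
perturbation of $\ell$ has indices at most $m$. So $X^\circ$ is obtained from
$N$ by attaching cells of dimension at least $m\geq4$, and
\begin{equation}\label{lefschetz}
H_2(N,\bZ)\simeq H_2(X^\circ,\bZ),\qquad H^2(X^\circ,\bR)\simeq H^2(N,\bR).
\end{equation}

\section{hk-boundaries}\label{boundaries}

\begin{definition}
An \textbf{hk-boundary} is a compact connected manifold $N$ of dimension $4n-1$
with a triple $\gamma=(\gamma_1,\gamma_2,\gamma_3)$ of smooth closed 2-forms,
such that for every $x\in N$ there is a linear isomorphism of $T_xN$ onto the
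hyperplane $\{\Re z_1=0\}\subset\bH^n$ under which $\gamma$ corresponds to the
restriction of $\omega^o$.
\end{definition}

Since $\Sp_n$ is transitive on hyperplanes, rotations of hk-boundaries are
hk-boundaries, and a hyperk\"ahler structure induces such a triple on every real
hypersurface. The model shows that
$$
T^{0,1}N:=\ker(\gamma_2+i\gamma_3)\subset T^\bC N
$$
has rank $m-1$ and meets its conjugate trivially. It is involutive because
$\gamma_2+i\gamma_3$ is closed. It is thus a CR structure, and on a hypersurface
it is the one induced by $I$.

\begin{definition}
An hk-boundary is \textbf{strictly pseudoconvex} if its CR structure has
definite Levi form. It is \textbf{non-resonant} if every class$c\in H_2(N,\bZ)$ with $\int_c\gamma_2=\int_c\gamma_3=0$ also satisfies
$\int_c\gamma_1=0$.
\end{definition}

Strict pseudoconvexity is an open condition, and there are only countably many
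period vectors $\int_c\gamma\in\bR^3$. Hence \emph{a strictly pseudoconvex
hk-boundary can be made non-resonant by an arbitrarily small rotation.} The use
of a generic complex structure to avoid such classes is familiar from
Kronheimer's work \cite{Kr}.

\begin{definition}\label{deffilling}
A \textbf{filling} of an hk-boundary $(N,\gamma)$ is a hyperk\"ahler manifold
$(M,\omega)$ with boundary $N$ and $\iota^*\omega=\gamma$, for which the
following hold after some simultaneous rotation of $\omega$ and $\gamma$.
\begin{itemize}[itemsep=3pt,leftmargin=20pt]
\item[a)] $\gamma$ is strictly pseudoconvex, and the identity of $N$ extends to
a biholomorphism of $(M,I)$ onto the regular locus $X^\circ$ of the Stein
filling.
\item[b)] Near each singular point of $X$ we have $\omega_1=dd^cU$, where $U$
extends continuously to that point.
\end{itemize}
\end{definition}

So a filling becomes compact on adding finitely many points. The definition
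includes the smooth case:

\begin{lem}\label{compactfilling}
A compact connected hyperk\"ahler manifold $M$ whose boundary is connected and
strictly pseudoconvex for $I$ is a filling of its boundary.
\end{lem}

\begin{proof}
For $a$ near $(1,0,0)$ the boundary is strictly pseudoconvex for $I_a$. By
Grauert's theorem, $(M,I_a)$ is then a modification of the Stein filling at
finitely many points. If its exceptional set is not empty, it contains a compact
curve, whose period vector is a non-zero multiple of $a$. As $H_2(M,\bZ)$ is
countable, this happens for only countably many $a$.
\end{proof}

\section{The main theorems}\label{main}
\noindent
From now on $n\geq2$.

\subsection{Existence and uniqueness of fillings}

\begin{theo}\label{thm_exist}
Let $(N,\gamma)$ be a strictly pseudoconvex hk-boundary with Stein filling
$\ol X$. Suppose that $\gamma$ is non-resonant or that $X$ is smooth. Then the
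singular points of $X$ are symplectic singularities, and $X^\circ$ carries a
hyperk\"ahler structure which induces $\gamma$, has the complex structure of $X$
as $I$, and satisfies condition \textup{b)} of Def.\ \ref{deffilling}.

In particular, every strictly pseudoconvex hk-boundary of dimension at least
seven has a filling.
\end{theo}

\begin{theo}\label{thm_unique}
Any two fillings of an hk-boundary $(N,\gamma)$ are isomorphic, by a
diffeomorphism which is the identity on $N$. If $\gamma$ is strictly
pseudoconvex and non-resonant, then it is induced by a compact hyperk\"ahler
manifold with strictly pseudoconvex boundary if and only if its Stein filling is
smooth.
\end{theo}

\subsection{Extension of hyperk\"ahler metrics}

\begin{cor}\label{hartogs}
Let $W$ be a connected Stein manifold of dimension $2n$, and let $K\subset W$ be
compact with $W\setminus K$ connected. Every hyperk\"ahler structure on
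$W\setminus K$ for which $I$ is the complex structure of $W$ extends uniquely to
a hyperk\"ahler structure on $W$.
\end{cor}

For example, points and compact totally real submanifolds of a complex manifold
have Stein neighbourhoods. They are therefore removable singularities, with no
bound assumed on the metric or its curvature. In the next statement no complex
manifold is given on the inside.

\begin{cor}\label{holes}
Let $N$ be a compact connected hypersurface in a hyperk\"ahler manifold of
dimension $4n$. Suppose that $N$ is strictly pseudoconvex for some $I_a$, as is
the case if its second fundamental form is definite. Then a collar on the
pseudoconvex side of $N$ is isomorphic to a collar of the boundary in a filling.
\end{cor}

Thus whatever lies on the inner side of $N$ may be cut away and replaced by a
compact hyperk\"ahler space with finitely many symplectic singularities. This
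applies, for instance, to any asymptotically conical hyperk\"ahler end with
smooth compact link. Finally, we answer the question of \cite{FLS} for strictly
pseudoconvex boundaries in higher dimensions.

\begin{cor}\label{stability}
Let $M$ be a compact connected hyperk\"ahler $4n$-manifold with connected
strictly pseudoconvex boundary $(N,\gamma)$. Every hk-boundary $(N,\gamma')$
with $\gamma'$ sufficiently $C^\infty$-close to $\gamma$ is induced by a
hyperk\"ahler structure on $M$.
\end{cor}

\section{Closed forms on the Stein filling}\label{forms}
\noindent
In this section and the next, $(N,\gamma)$ satisfies the hypotheses of Theorem
\ref{thm_exist}, and we use the notation of Sect.\ \ref{stein}.

\begin{lem}\label{Omega}
There is a closed holomorphic 2-form $\Omega$ on $Y$, non-degenerate on
$X^\circ$, with $\iota^*\Omega=\gamma_2+i\gamma_3$. The singularities of $X$ are
symplectic, hence rational. The form $\Omega$ is exact near $F$, and
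$\mu=c_n(\Omega\wedge\ol\Omega)^n$ vanishes exactly on $F$.
\end{lem}

\begin{proof}
In holomorphic coordinates $\zeta^j$ near a point of $N$, the forms
$\iota^*d\zeta^j$ are a basis of the annihilator of $T^{0,1}N$. Hence
$\gamma_2+i\gamma_3=\sum_{j<k}h_{jk}\,\iota^*(d\zeta^j\wedge d\zeta^k)$.
Contracting the equation $d(\gamma_2+i\gamma_3)=0$ with $T^{0,1}N$ shows that
the $h_{jk}$ are CR functions. Near $\ol X$, the sheaf of reflexive 2-forms is
the kernel of a morphism of free sheaves, as one sees by dualising a
presentation of its dual. Applying S2 to the components, we obtain a holomorphic
2-form $\Omega$ on $X^\circ$ with the required pull-back. The holomorphic form
$d\Omega$ vanishes along $N$, so it is zero. The zero divisor of $\Omega^n$ does
not meet $N$. It is empty, since otherwise the strictly plurisubharmonic
function $\ell$ would attain a maximum on it.

At an isolated singularity of dimension $m$, holomorphic forms of degree at most
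$m-2$ extend to any resolution \cite{SS,Fl}. As $m\geq4$, the form $\Omega$
extends to $Y$. This says that the singularities are symplectic, and such
singularities are rational and Gorenstein \cite[Prop.~1.3]{Be2}.

Exactness near $F$ is a known property of symplectic singularities (cf.\
\cite{Ka}), and we recall the argument. Let $V$ be the preimage of a union of
small balls about the singular points. It retracts onto $F$, and
$H^2(V,\cO)=0$. For the mixed Hodge structure of the projective normal crossing
variety $F$, the group $H^2(F,\cO_F)$ is the zeroth graded piece of the Hodge
filtration of $H^2(F,\bC)$. The projection onto it factors through $H^2(V,\cO)$,
so it vanishes. Since the weights are at most $2$, Hodge symmetry shows that
$H^2(F,\bC)$ is pure of type $(1,1)$. It therefore injects into the sum of the
groups $H^{1,1}(F_j)$, where $F_j$ are the components of $F$. Consequently the
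holomorphic form $\Omega$ pulls back to zero on each $F_j$, and its class in
$H^2(V,\bC)=H^2(F,\bC)$ is zero. Finally, a 2-form vanishing on a hyperplane has
rank at most $2$, so $\Omega^n=0$ along $F$.
\end{proof}

\begin{lem}\label{reps}
A class in $H^2(Y,\bC)$ which vanishes near $F$ is represented by a closed
holomorphic 2-form. If it is real, it is also represented by a closed real
$(1,1)$-form which vanishes near $F$.
\end{lem}

\begin{proof}
We work on $Y^+$, which retracts onto $Y$. Choose a representative $\varpi$
vanishing near $F$, real if the class is real. By rationality,
$H^j(Y^+,\cO)=0$ for $j>0$, and the same holds for the preimage of any Stein
open set. So $\varpi^{0,2}=\db\vartheta$ for a $(0,1)$-form $\vartheta$. Near
$F$ the form $\vartheta$ is $\db$-closed, hence $\db$-exact, and after
subtracting $\db$ of a cut-off primitive we may assume that it vanishes there.
In the real case, $\varpi-d(\vartheta+\bar\vartheta)$ is the required
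$(1,1)$-form.

The $(1,1)$-part of $\varpi-d\vartheta$ is $\db$-closed and vanishes near $F$.
Since $X^+$ is Stein, $H^1(Y^+,\Omega^1_{Y^+})$ is the space of sections of
$R^1\pi_*\Omega^1_{Y^+}$, a sheaf supported at the singular points. So this
$(1,1)$-part equals $\db\vartheta'$ for a $(1,0)$-form $\vartheta'$. Then
$\varpi-d\vartheta-d\vartheta'$ is closed and of type $(2,0)$.
\end{proof}

\begin{lem}\label{theta}
There is a closed real $(1,1)$-form $\theta$ on $Y$ which vanishes near $F$ and
satisfies $\iota^*\theta=\gamma_1$.
\end{lem}

\begin{proof}
By \eqref{lefschetz}, $[\gamma_1]$ extends to a class $\mathfrak a$ on
$X^\circ$. Suppose that $F$ is not empty, so that $\gamma$ is non-resonant, and
let $V$ be a neighbourhood of $F$ on which $\Omega$ is exact. An integral
2-cycle in $V\setminus F$ is homologous in $X^\circ$ to a cycle in $N$, on which
$\gamma_2$ and $\gamma_3$ then have zero periods. So $\gamma_1$ has zero period
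on it as well. Hence $\mathfrak a$ vanishes on $V\setminus F$, and it extends to
a class on $Y$ vanishing near $F$.

In either case, Lemma \ref{reps} gives a closed real $(1,1)$-form $\theta_0$,
vanishing near $F$, with $\iota^*\theta_0-\gamma_1=d\lambda$ for a real 1-form
$\lambda$ on $N$. The left hand side vanishes on pairs of vectors in $T^{0,1}N$,
so $\lambda|_{T^{0,1}N}$ is $\db_b$-closed. Rational singularities are
Cohen--Macaulay, so by S3 it equals $\db_b\varphi$ for a complex function
$\varphi$. Extend $\varphi$ smoothly to $Y$, with support near $N$. The real
forms $\lambda$ and $\iota^*(\db\varphi+\p\bar\varphi)$ agree on the complex
tangent spaces of $N$. Their difference is therefore
$h\,\iota^*d^c\rho=\iota^*d^c(h\rho)$ for a real function $h$ supported near
$N$. Thus $d\lambda=\iota^*dd^c(2\Im\varphi+h\rho)$, and we may take
$\theta=\theta_0-dd^c(2\Im\varphi+h\rho)$.
\end{proof}

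The triple $(\theta,\Re\Omega,\Im\Omega)$ has the correct boundary values, but
in the interior it satisfies no algebraic condition. Nevertheless, its top
degree integrals are those of a hyperk\"ahler structure. On compact manifolds,
the link between such a relation and the vanishing of $(n{+}1)$-st powers is due
to Verbitsky and Bogomolov, see \cite{Bo}.

\begin{prop}[Fujiki relation with boundary]\label{fujiki}
There is a constant $C$ such that
$$
P(x):=\int_Y(x_1\theta+x_2\Re\Omega+x_3\Im\Omega)^m=C\,q(x)^n .
$$
In particular,
\begin{equation}\label{masses}
\int_Y\theta^m=\int_Y\mu,\qquad
b_n\int_Y\theta^2\wedge\Theta^{n-1}=n\int_Y\mu .
\end{equation}
\end{prop}

\begin{proof}
The forms $\Omega_\zeta=\Omega+2\zeta\theta-\zeta^2\ol\Omega$, $\zeta\in\bC$,
correspond to null vectors of $q$, whose multiples are dense in the null cone.
Write $\Omega_\zeta^{n+1}=\sum_j\zeta^j\Pi_j$. Each $\Pi_j$ is closed and of
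pure type $(2n+2-j,\,j)$, and $\iota^*\Pi_j=0$ by \eqref{flat}. Let $Q$ be a
monomial of degree $n-1$ in $\theta,\Omega,\ol\Omega$. By Stokes' theorem,
$\int_Y\Pi_j\wedge Q$ depends only on the class of $Q$ in $H^{2n-2}(Y,\bC)$.

The classes of $\theta$, $\Omega$ and $\ol\Omega$ vanish near $F$. By Lemma
\ref{reps}, they have holomorphic representatives and, by conjugation,
antiholomorphic ones. So we may replace $Q$ by a form of type $(2n-2,0)$, which
shows that the integral vanishes unless $j=2n$. We may equally replace $Q$ by a
form of type $(0,2n-2)$, which shows that it vanishes unless $j=2$. Since
$n\geq2$, it vanishes for every $j$.

It follows that all derivatives of $P$ of order at most $n-1$ vanish on the null
cone. As $q$ is irreducible, $q^n$ divides $P$, and the first assertion follows
by comparing degrees. Comparing coefficients with \eqref{flat}, we see that for
every homogeneous polynomial $R$ of degree $m$,
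$$
\int_YR(\theta,\Re\Omega,\Im\Omega)=C\,\frac{R(\omega^o)}{(\omega_1^o)^m}.
$$
By the normalisation of $b_n$ and $c_n$, the integrals of $\theta^m$, $\mu$ and
$b_n\theta^2\wedge\Theta^{n-1}$ are $C$, $C$ and $nC$.
\end{proof}

\section{The existence of fillings}\label{existence}
\centerline{\sc Proof of Theorem \ref{thm_exist}}
\medskip
\noindent
The candidate for $\omega_1$ is supplied by the following proposition, which is
proved in the appendix.

\begin{prop}\label{dirichlet}
There is a function $u\in C^0(\ol X)\cap C^\infty(X^\circ)$ such that
$\omega_1:=\theta+dd^cu$ is a K\"ahler form on $X^\circ$ and
$$
\omega_1^m=\mu,\qquad u|_N=0 .
$$
Moreover, for a sequence $\ve\to0$ there are functions $u_\ve\in C^\infty(Y)$,
vanishing on $N$, with the following properties. The forms
$\omega_\ve=\theta+\ve\kappa_0+dd^cu_\ve$ are K\"ahler on $Y$, the volume forms
$\omega_\ve^m$ tend uniformly to $\mu$, and $u_\ve\to u$ smoothly on compact
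subsets of $X^\circ$, including the boundary.
\end{prop}

Define functions $f$ and $f_\ve$ on $N$ by $du=f\,d\rho$ and
$du_\ve=f_\ve\,d\rho$. We must show that $f=0$ and that
$(\omega_1,\Re\Omega,\Im\Omega)$ is a hyperk\"ahler structure.

\medskip
\noindent\textbf{Step 1: Two boundary integrals.}

\noindent
Let $x\in N$. The isomorphism of $T_xN$ with $\{\Re z_1=0\}$ is complex linear
on the complex tangent space, so it extends to a complex linear isomorphism
$T_xY\simeq\bC^m$. Under this isomorphism $\Omega$ becomes $\Omega^o$, the
complex tangent space becomes $T'$, and $\theta|_{T'}=\omega^o_1|_{T'}$. Also
$d\rho\wedge d^c\rho=c\,\nu$ with $c>0$. Let $\sigma$ be the positive volume
form on $N$ defined by $d\rho\wedge\sigma=c\,\mu$, and put
$$
\alpha_s=\theta+s\,dd^c\rho\qquad\text{at the points of }N,\quad s\in\bR .
$$

Write $\theta_\ve=\theta+\ve\kappa_0$, and recall that $\theta_\ve=\theta$ near
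$N$. Along $N$, the form $dd^cu_\ve-f_\ve\,dd^c\rho$ lies in the ideal generated
by $d\rho$ and $d^c\rho$. So for a closed form $\Xi$ of type $(m-k,m-k)$,
Stokes' theorem gives
\begin{align*}
\int_Y(\omega_\ve^k-\theta_\ve^k)\wedge\Xi
&=\int_0^1\!\!\int_Yk\,dd^cu_\ve\wedge(\theta_\ve+t\,dd^cu_\ve)^{k-1}
\wedge\Xi\ dt\\
&=\int_N\int_0^{f_\ve}k\,d^c\rho\wedge\alpha_s^{k-1}\wedge\Xi\ ds .
\end{align*}
Now $k\,d\rho\wedge d^c\rho\wedge\alpha_s^{k-1}$ is $c$ times the derivative of
$(\alpha_s+t\nu)^k$ at $t=0$. We take first $k=m$, $\Xi=1$, and then $k=2$,
$\Xi=b_n\Theta^{n-1}$. By \eqref{DS} and \eqref{derivs},
\begin{align}
\int_Y(\omega_\ve^m-\theta_\ve^m)
&=\int_N\Big(\int_0^{f_\ve}\rD'(\alpha_s)\,ds\Big)\sigma,\label{st1}\\
b_n\int_Y(\omega_\ve^2-\theta_\ve^2)\wedge\Theta^{n-1}
&=\int_N\Big(\int_0^{f_\ve}\rS'(\alpha_s)\,ds\Big)\sigma .\label{st2}
\end{align}

Let $\ve\to0$. By \eqref{masses}, the left hand side of \eqref{st1} tends to
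zero, so
\begin{equation}\label{lim1}
0=\int_N\Big(\int_0^{f}\rD'(\alpha_s)\,ds\Big)\sigma .
\end{equation}
In \eqref{st2}, the form $\omega_\ve^2\wedge\Theta^{n-1}$ is non-negative by
Lemma \ref{amgm}. Fatou's lemma and \eqref{masses} therefore give
\begin{equation}\label{lim2}
\int_{X^\circ}\big(\rS(\omega_1)-n\big)\mu\ \leq\
\int_N\Big(\int_0^{f}\rS'(\alpha_s)\,ds\Big)\sigma .
\end{equation}

\medskip
\noindent\textbf{Step 2: The signs.}

\noindent
Subtracting \eqref{lim1} from \eqref{lim2}, we obtain
\begin{equation}\label{chain}
\int_{X^\circ}\big(\rS(\omega_1)-n\big)\mu\ \leq\
\int_N\Big(\int_0^{f}\big(\rS'(\alpha_s)-\rD'(\alpha_s)\big)\,ds\Big)\sigma .
\end{equation}
Since $\rD(\omega_1)=1$, the integrand on the left is non-negative by Lemma
\ref{amgm}. On $T'$ we have $\alpha_0=\omega_1^o$ and $\alpha_f=\omega_1$, so
$\alpha_s$ is positive on $T'$ for all $s$ between $0$ and $f$. The Levi form
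$dd^c\rho|_{T'}$ is positive definite. By Lemma \ref{boundaryineq}, for such
$s\neq0$ the difference $\rS'(\alpha_s)-\rD'(\alpha_s)$ has the sign opposite to
that of $s$. Hence the inner integral on the right of \eqref{chain} is negative
wherever $f\neq0$, whichever sign $f$ has.

Both sides of \eqref{chain} must therefore vanish, and
$$
\rS(\omega_1)\equiv n,\qquad f\equiv0 .
$$
By the first identity and Lemma \ref{amgm}, the closed forms
$(\omega_1,\Re\Omega,\Im\Omega)$ are a hyperk\"ahler structure on $X^\circ$. By
the second, $\iota^*d^cu=0$, so $\iota^*\omega_1=\iota^*\theta=\gamma_1$. Near a
singular point $\theta$ vanishes, and $u$ is a continuous potential for
$\omega_1$. The singularities are symplectic by Lemma \ref{Omega}. The last
assertion of the theorem follows by a small rotation. \qed

\section{The uniqueness of fillings}\label{uniqueness}
\centerline{\sc Proof of Theorem \ref{thm_unique} and of the corollaries}
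\medskip
\noindent
We begin near the boundary.

\begin{lem}\label{cauchy}
Let $N$ be a real hypersurface in a complex manifold. Let $\omega,\omega'$ be
hyperk\"ahler structures on one side of $N$, smooth up to $N$, both having the
given complex structure as $I$. If they induce the same triple on $N$, they
coincide near $N$.
\end{lem}

\begin{proof}
The holomorphic forms $\Omega$ and $\Omega'$ have the same boundary values, so
they agree near $N$. Hence $\omega_1^m=\omega_1'^{\,m}$ there, and
$\tau=\omega_1'-\omega_1$ satisfies
$$
\tau\wedge\sum_{j=0}^{m-1}\omega_1^j\wedge\omega_1'^{\,m-1-j}=0 .
$$
The sum is a positive $(m-1,m-1)$-form, so it equals $\hat\omega^{m-1}$ for a
Hermitian metric $\hat\omega$. Extend $\hat\omega$ smoothly across $N$, and
extend $\tau$ by zero. As $\iota^*\tau=0$, the extended form is closed as a
current. It is primitive and of type $(1,1)$, so
$*\tau=-\tau\wedge\hat\omega^{m-2}/(m-2)!$. Thus $(d+d^*)\tau=B\tau$ for a
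smooth bundle map $B$. By elliptic regularity $\tau$ is smooth, and by unique
continuation \cite{AKS} it vanishes near $N$.
\end{proof}

\begin{lem}\label{collar}
Let $M$ be a hyperk\"ahler manifold whose boundary $(N,\gamma)$ is compact,
connected and strictly pseudoconvex for $I$. Let $M'$ be a filling of
$(N,\gamma)$ with $(M',I)=X^\circ$. Then the identity of $N$ extends to an
isomorphism between collars of $N$ in $M$ and in $M'$.
\end{lem}

\begin{proof}
At boundary points, $M$ has holomorphic coordinates which are smooth up to the
boundary \cite{Ca}. By Lewy's theorem, the CR embedding
$N\subset X^+\subset\bC^k$ extends holomorphically to a collar of $N$ in $M$.
The extension takes values in $X^+$ and is a local diffeomorphism along $N$. It
maps the pseudoconvex side to the pseudoconvex side. Now apply Lemma
\ref{cauchy}.
\end{proof}

Two fillings may be Stein for different complex structures. To compare them we
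use the following observation, which is basic in the theory of quaternionic
plurisubharmonic functions \cite{AV}.

\begin{lem}\label{levi}
On a hyperk\"ahler $4n$-manifold, let $\ell$ be strictly plurisubharmonic for
one of the complex structures $I_a$. Then its Levi form for any other $I_{a'}$
has at least $n$ positive eigenvalues at every point.
\end{lem}

\begin{proof}
Up to a positive constant, the Levi form for $I_a$ is
$v\mapsto\Hess\ell(v,v)+\Hess\ell(I_av,I_av)$. Its trace on a quaternionic line
is therefore independent of $a$, and so is positive. An $I_{a'}$-complex
subspace $V$ of dimension $n+1$ contains a quaternionic line, because it meets
$I_bV$ non-trivially for $b\perp a'$. Hence the Levi form for $I_{a'}$ cannot be
non-positive on $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_unique}]
Let $M$ and $M'$ be fillings, with $(M,I_a)=X^\circ$ and
$(M',I_{a'})=X'^\circ$. Let $\ell$ be the function \eqref{ell} on $M$. By Lemma
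\ref{levi}, its Levi form for $I_{a'}$ has at least two positive eigenvalues. In
particular, the Levi form of $N=\p M$ for $I_{a'}$, which is definite, is
positive. Lemma \ref{collar} then gives an isomorphism $\Phi$ of a collar in $M$
onto a collar in $M'$.

We next use the Hartogs theorem of Andreotti and Grauert (\cite{AG}, see also
\cite{HeL}): if a connected complex manifold carries a smooth proper function
$\ell$ to $(-\infty,0)$ whose Levi form has at least two positive eigenvalues
everywhere, then holomorphic functions on $\{\ell>-\delta\}$ extend to the whole
manifold. So $\Phi$ extends to an $I_{a'}$-holomorphic map $M\to\bC^k$, which
takes values in $X'^+$ by the identity theorem. An extended function $h$ takes
no new value $c$, because $1/(h-c)$ extends as well. Since $\ol{X'}$ is
holomorphically convex, $\Phi(M)\subset\ol{X'}$. By the maximum principle,
interior points go to interior points.

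Let $Z=\Phi^{-1}(\Sing X')$. This is a proper analytic subset of $(M,I_{a'})$,
so $M\setminus Z$ is connected. By real analyticity, $\Phi^*\omega'=\omega$ on
$M\setminus Z$. Let $x\in Z$, and let $U$ be a continuous potential for
$a'\cdot\omega'$ near $\Phi(x)$. Off $Z$, the function $U\circ\Phi$ differs from
a smooth local potential for $a'\cdot\omega$ by a pluriharmonic function. That
function is continuous across $Z$, hence pluriharmonic across $Z$. So
$U\circ\Phi$ is smooth and strictly plurisubharmonic near $x$. As it is constant
on $Z$ near $x$, the set $Z$ is discrete.

Exchanging the two fillings, we obtain $\Psi\colon M'\to\ol X$ and a discrete
set $Z'\subset M'$ with the same properties. The composite $\Psi\circ\Phi$ is a
local isometry on the complement of the closed countable set
$Z\cup\Phi^{-1}(Z')$. This complement is connected and the composite is the
identity near $N$, so it is the identity throughout. Hence $\Phi$ is injective
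on a dense open set. At a point $x\in Z$, it would be a finite map of degree one
from a smooth germ onto the normal germ $(X',\Phi(x))$, and so an isomorphism.
This is impossible, since $\Phi(x)$ is singular. Thus $Z$ is empty, as is $Z'$,
and $\Phi$ and $\Psi$ are mutually inverse isomorphisms.

Finally, let $\gamma$ be strictly pseudoconvex and non-resonant. By Theorem
\ref{thm_exist}, $X^\circ$ is a filling, and it is compact if and only if $X$ is
smooth. The second assertion now follows from the first and Lemma
\ref{compactfilling}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hartogs}]
Take a strictly plurisubharmonic exhaustion of $W$, and a regular value so large
that $K$ lies in one component $X$ of the sublevel set. Its boundary $N$ is
connected, by the Morse theory used for \eqref{lefschetz}. The given structure
makes $N$ a strictly pseudoconvex hk-boundary whose Stein filling is the smooth
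manifold $\ol X$. Theorem \ref{thm_exist} gives a hyperk\"ahler structure on
$\ol X$, which by Lemma \ref{cauchy} agrees with the given one near $N$.
Together with the given structure outside $X$, it defines a hyperk\"ahler
structure on $W$. By real analyticity this agrees with the given one on the
connected set $W\setminus K$, and it is the only such extension.
\end{proof}

\begin{proof}[Proof of Corollary \ref{holes}]
Rotate so that the induced triple is strictly pseudoconvex and non-resonant, and
apply Theorem \ref{thm_exist} and Lemma \ref{collar}. If $\mathrm{II}$ is the
second fundamental form, the Levi form for $I_a$ is a multiple of
$\mathrm{II}(v,v)+\mathrm{II}(I_av,I_av)$, so it is definite when $\mathrm{II}$
is.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stability}]
By Lemma \ref{compactfilling} we may rotate so that $M=\ol X$, with $X^+$ a
Stein submanifold of $\bC^k$. By S3, $H^{0,1}(N)=0$. In dimension at least five,
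this implies that CR embeddings of $N$ are stable \cite{Ta}. Indeed, Kohn's
estimate for $(0,1)$-forms then holds uniformly for all nearby CR structures, so
a small correction makes the embedding $N\subset\bC^k$ a CR map for $\gamma'$.
Compose it with a holomorphic retraction of a neighbourhood of $X^+$ onto $X^+$.
The result is a CR embedding of $(N,\gamma')$ in $X^+$ close to the inclusion.
Its image bounds a smooth Stein domain, and the embedding extends to a
diffeomorphism of $M$ onto the closure of that domain. Now apply Theorem
\ref{thm_exist}.
\end{proof}

\section{Construction of a hyperk\"ahler metric from its boundary}\label{recipe}
\noindent
The proofs amount to the following procedure for a strictly pseudoconvex
hk-boundary $(N,\gamma)$ of dimension at least seven.

\smallskip
\noindent\textbf{Step 1.} \emph{Choose a complex structure.} Rotate $\gamma$
slightly so that it is non-resonant.

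\smallskip
\noindent\textbf{Step 2.} \emph{Construct the space.} Form the Stein filling
$\ol X$ of the CR structure $\ker(\gamma_2+i\gamma_3)$.

\smallskip
\noindent\textbf{Step 3.} \emph{Extend the forms.} Extend $\gamma_2+i\gamma_3$
to a holomorphic form $\Omega$, and $\gamma_1$ to a closed $(1,1)$-form $\theta$
vanishing near the singular points.

\smallskip
\noindent\textbf{Step 4.} \emph{Solve one scalar equation.} Find $u$ with
$u|_N=0$, $\theta+dd^cu>0$ and
$(\theta+dd^cu)^{2n}=c_n(\Omega\wedge\ol\Omega)^n$.

\smallskip
\noindent
The filling is $X^\circ$ with the triple $(\theta+dd^cu,\Re\Omega,\Im\Omega)$.
Up to isomorphism, it depends on none of the choices made.

\begin{rem}
Theorem \ref{thm_exist} and Corollary \ref{hartogs} fail for $n=1$. The
Eguchi--Hanson metric on the resolution of $\bC^2/{\pm1}$ pulls back to a
hyperk\"ahler metric on $\bC^2\setminus\{0\}$, compatible with the standard
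complex structure and unbounded at the origin. In the proof, the two exceptional
values $j=2$ and $j=2n$ of Proposition \ref{fujiki} coincide when $n=1$, and
$\rD'=\rS'$ identically.
\end{rem}

\begin{rem}
Singular points cannot be avoided. The filling of the unit sphere in
$\bH^n/{\pm1}$ is the punctured unit ball of this quotient. By Theorem
\ref{thm_unique}, this hk-boundary is not the strictly pseudoconvex boundary of
any compact hyperk\"ahler manifold.
\end{rem}

\begin{rem}
Non-resonance is needed in the smoothness criterion. Consider a disc bundle in
$T^*\bC P^n$ with Calabi's metric, and the complex structure of the cotangent
bundle. Its boundary is resonant, and the Stein filling is singular, being
obtained by contracting the zero section. After a small generic rotation the
Stein filling is the disc bundle itself.
\end{rem}

\appendix
\section{The Dirichlet problem on the Stein filling}
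\noindent
Here we prove Proposition \ref{dirichlet}. If $X$ is smooth, it follows directly
from the theorem quoted in Sect.\ \ref{A1}. For singular $X$ and $\theta=0$,
closely related results are due to Guedj, Guenancia and Zeriahi \cite{GGZ} and
X.~Fu \cite{Fu}. As the class of $\theta$ need not vanish, we give a proof. It
follows the method of \cite{CKNS}, with a barrier adapted to $F$. Constants $C$
are independent of $\ve$.

\subsection{Smooth approximations}\label{A1}
Let $\chi\colon Y\to[0,1]$ be smooth, equal to $1$ near $F$, and supported in an
interior open set on which $\theta=0$ and $\kappa_0>0$. Choose $c_0>0$ with
$\kappa_0^m\geq2c_0\kappa^m$ on the support of $\chi$. For $0<\ve\leq1$ set
$$
\theta_\ve=\theta+\ve\kappa_0,\qquad \mu_\ve=\mu+c_0\ve^m\chi\,\kappa^m>0 .
$$
The form $dd^c\rho$ is non-negative on $Y$ and positive off $F$. So there is a
constant $A_1$, independent of $\ve$, with $\theta_\ve+A_1dd^c\rho>0$ on $Y$.
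Since $\mu$ vanishes on $F$, we have $\theta_\ve^m\geq\mu_\ve$ on a
neighbourhood of $F$ depending on $\ve$. Hence
$(\theta_\ve+A_\ve dd^c\rho)^m\geq\mu_\ve$ on $Y$ for a large constant $A_\ve$.

On a compact K\"ahler manifold with boundary, the non-degenerate Dirichlet
problem for the complex Monge--Amp\`ere equation has a smooth solution whenever
it has a smooth subsolution with the prescribed boundary values
\cite{GL,Bou}. We thus obtain $u_\ve\in C^\infty(Y)$ with
\begin{equation}\label{MA}
\omega_\ve=\theta_\ve+dd^cu_\ve>0,\qquad \omega_\ve^m=\mu_\ve,\qquad
u_\ve|_N=0 .
\end{equation}
We write $\tr$ for the trace with respect to $\omega_\ve$, and $L=\tr dd^c$.

\subsection{A barrier}
Let $b$ be the sum of the multiplicities of $E$, and put $\beta=1/(mb)$. On
$X^\circ$ define
$$
\eta=dd^ce^{\beta\ell}=\beta e^{\beta\ell}
(\kappa+\beta\,d\ell\wedge d^c\ell),\qquad
\eta^m=\beta^me^{m\beta\ell}\big(1+\beta|\p\ell|^2_\kappa\big)\kappa^m .
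$$
Near a point of $F$ there are coordinates $t_j$ in which
$\ell=\sum b_j\log|t_j|^2$ up to a smooth function, with $\sum b_j\leq b$. If
$t$ is the least of the moduli $|t_j|$ occurring in the sum, then
$e^{m\beta\ell}\geq t^2/C$ and $1+\beta|\p\ell|_\kappa^2\geq1/(Ct^2)$. So
$\eta^m\geq\kappa^m/C$ on $X^\circ$, and we can fix $A$ with
$(A\eta)^m\geq2^m\mu_\ve$ for all $\ve$. The function
$$
v=A(e^{\beta\ell}-1)+A_1\rho
$$
is continuous on $Y$, smooth on $X^\circ$ and zero on $N$. It satisfies
$\theta_\ve+dd^cv\geq A\eta$. By the inequality of the means,
\begin{equation}\label{barrier}
A\tr\eta\geq2m,\qquad L(v-u_\ve)\geq A\tr\eta-m\geq\tfrac A2\tr\eta .
\end{equation}

\begin{lem}\label{maxprinc}
Let $\varphi\in C^\infty(Y)$ satisfy $L\varphi\geq-C_1\tr\eta$ on $X^\circ$,
with $C_1\geq0$, and put $B=1+2C_1/A$. Then
$\varphi\leq\max_N\varphi+B(u_\ve-v)$.
\end{lem}

\begin{proof}
By \eqref{barrier}, the function $\varphi+B(v-u_\ve)$ has no interior maximum on
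$X^\circ$. Nor can it have a maximum on $F$. Indeed, $e^{\beta\ell}$ vanishes on
$F$ and is at least $t^{2/m}/C$ along the ray on which all the $t_j$ above equal
$t$, whereas the other terms are Lipschitz. So the maximum is attained on $N$.
\end{proof}

Taking $\varphi=0$ gives $u_\ve\geq v$. Also $\tr_\kappa dd^cu_\ve\geq-C$. Hence
$u_\ve\leq u^+$, where $u^+$ is the solution of
$\tr_\kappa dd^cu^+=-C$ that vanishes on $N$. These inequalities bound $u_\ve$
on $Y$, and its gradient on $N$, uniformly in $\ve$.

\subsection{Derivative estimates}
By Cartan's Theorem A, applied to $\pi_*\big(TY^+\otimes\cO(-2E)\big)$, there
are finitely many holomorphic vector fields on $Y^+$ which vanish along $2E$ and
span the tangent space at every point of $X^\circ$. Let $\xi$ be the real part
of a combination of them with constant coefficients of modulus at most $1$.

The Lie derivatives $\cL_\xi\theta_\ve$ and $\cL_\xi^2\theta_\ve$ are real
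$(1,1)$-forms of size $O(|s_E|)$. Since
$\eta\geq\beta e^{\beta\ell}\kappa\geq|s_E|\,\kappa/C$, they lie between
$-C\eta$ and $C\eta$. Let $\dv\xi$ be the divergence with respect to $\mu_\ve$.
We claim that $\dv\xi$ and $\xi(\dv\xi)$ are uniformly bounded. This is clear
away from $F$. Near $F$ we have $\mu_\ve=(g+c_0\ve^m)\kappa^m$, where $g$ is a
positive smooth function times a product of powers of the $|t_j|^2$. As $\xi$
vanishes on $F$, we have $\xi g=hg$ with $h$ smooth. Putting
$r=g/(g+c_0\ve^m)\in[0,1]$, we find
$$
\xi\log(g+c_0\ve^m)=hr,\qquad \xi r=hr(1-r),
$$
which proves the claim.

The flow of $\xi$ is holomorphic, so $\cL_\xi$ commutes with $dd^c$.
Differentiating \eqref{MA} once and twice along $\xi$, and using the concavity
of $\log\det$, we get
$$
L(\xi u_\ve)=\dv\xi-\tr\cL_\xi\theta_\ve,\qquad
L(\xi\xi u_\ve)\geq\xi(\dv\xi)-\tr\cL_\xi^2\theta_\ve .
$$
By the first inequality of \eqref{barrier}, Lemma \ref{maxprinc} applies to
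$\pm\xi u_\ve$ and to $\xi\xi u_\ve$. Hence, on $Y$,
\begin{equation}\label{C1C2}
|\xi u_\ve|\leq C,\qquad \xi\xi u_\ve\leq C+\max_N\xi\xi u_\ve .
\end{equation}

In a fixed collar of $N$, the equation \eqref{MA} does not depend on $\ve$, the
functions $u_\ve$ are bounded in $C^1$, and $v$ is a smooth strict subsolution
with $v\leq u_\ve$ and $v=u_\ve$ on $N$. The boundary estimate for second
derivatives \cite{Gu,GL,Bou} is proved by barrier arguments in half-balls
centred on the boundary, and uses only these data. It gives
$|\nabla^2u_\ve|\leq C$ on $N$. Now \eqref{C1C2} bounds the real Hessian of
$u_\ve$ from above on each compact subset of $X^\circ$. Together with
$dd^cu_\ve\geq-\theta_\ve$, this bounds the whole Hessian. On such subsets
\eqref{MA} is therefore uniformly elliptic, and the Evans--Krylov and Schauder
estimates, in the interior and at the boundary, bound all higher derivatives.

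A subsequence thus converges smoothly on compact subsets of $X^\circ$ to a
bounded function $u$, which satisfies $\theta+dd^cu>0$,
$(\theta+dd^cu)^m=\mu$ and $u|_N=0$.

\subsection{Continuity at the singular points}
Near $F$, the function $u$ is bounded and plurisubharmonic, so it extends
plurisubharmonically across $F$. On the compact connected fibre over a singular
point, the extension has a constant value $u_0$. By upper semicontinuity, it
remains to exclude a sequence $x_j$, tending to a point $x$ of this fibre, with
$u(x_j)\leq u_0-2\delta$ for some $\delta>0$.

Our vector fields span the tangent spaces off $F$. So \eqref{C1C2} and the
Nullstellensatz give $|\nabla u|\leq C\dist(\cdot,F)^{-k}$ for some $k\geq1$.
Work in a chart at $x$ and let $d_j=\dist(x_j,F)$. For large $j$ we have
$u\leq u_0-\delta$ on the ball $B(x_j,d_j^{k+1})$. Given $\delta'>0$, there is
an $r_0$ such that $u\leq u_0+\delta'$ on $B(x_j,r_0)$ for all large $j$. On the
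other hand, $B(x_j,2d_j)$ meets $F$, so the supremum of $u$ over this ball is at
least $u_0$. The supremum of $u$ over $B(x_j,r)$ is a convex function of
$\log r$. Comparing the three radii and letting $j\to\infty$, we obtain
$$
u_0\leq\frac{1}{k+1}(u_0-\delta)+\frac{k}{k+1}(u_0+\delta'),
$$
that is, $\delta\leq k\delta'$. This is false for small $\delta'$. Hence $u$ is
continuous on $\ol X$, and Proposition \ref{dirichlet} is proved. \qed

\end{document}
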